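\documentclass{article}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Gsc}{G_{\mathrm{sc}}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
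\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\bOx}{\overline{\O}^{\times}}
\newcommand{\tf}{[\tfrac{1}{p}]}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Line bundles on the $B_{\dR}^+$-affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the determinant line bundle on the $B_{\dR}^+$-affine Grassmannian of a simple group, and show that it freely generates the Picard group of every Schubert variety other than the point. It degenerates to the ample line bundle on the Witt vector affine Grassmannian and defines a central extension of the loop group.

We then determine its sections. On a Schubert variety they form a single irreducible representation instead of a Demazure module, and they all vanish on the boundary. Moreover, a non-minuscule Schubert variety has no non-constant map to any separated rigid space. Thus the line bundle of Bhatt--Scholze lifts to characteristic zero, while their projectivity theorem does not.
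\end{abstract}

\section{Introduction}
Let $p$ be a prime, let $C$ be a complete algebraically closed extension of $\Q_p$ with residue field $k$, and let $G$ be a split simple group of adjoint type over $\Z_p$. Each of the three discrete valuation rings
\[ C[[t]],\qquad W(k),\qquad B_{\dR}^+(C)\]
gives rise to an affine Grassmannian of $G$.

The geometry of the first two is governed by one line bundle. For $C[[t]]$, every non-trivial spherical Schubert variety has Picard group $\Z$, and the sections of the ample generator are dual to a Demazure module of the affine Kac--Moody algebra \cite{Kum02}\cite{Fal03}. For $W(k)$, the existence of the line bundle was conjectured by Zhu \cite{Zhu17}. Bhatt--Scholze constructed it and deduced that the Schubert varieties are perfections of projective varieties \cite{BS17}, and He--Zhou computed the Picard group of the affine flag variety \cite[Theorem~3.1]{HZ20}.

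The third is the Grassmannian $\Gr$ of Scholze--Weinstein \cite[Lecture~19]{SW20}, which underlies the moduli spaces of local shtukas and the geometric Satake equivalence of Fargues--Scholze \cite{FS21}. Its Schubert varieties $\Gr_{\leq\mu}$, indexed by dominant cocharacters, are proper spatial diamonds. The open orbit $\Gr_\mu\subseteq \Gr_{\leq \mu}$ has a Bia{\l}ynicki-Birula map
\[\beta\colon\Gr_\mu\to G/P_\mu\]
to a flag variety, which is an isomorphism if $\mu$ is minuscule \cite[\S3.4]{CS17}. In that case even the integral models are projective schemes, see \cite{AGLR}. For general $\mu$ there is no such scheme to work with. But line bundles still make sense in the $v$-topology, so one can ask:

\begin{Question}\label{q:existence}
What is the Picard group of $\Gr_{\leq\mu}$? Does the line bundle of Bhatt--Scholze deform to it?
\end{Question}
\begin{Question}\label{q:ample}
What are the sections of these line bundles? Do they map $\Gr_{\leq \mu}$ to a projective space?
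\end{Question}
We answer both questions. We are not aware of an earlier answer for any non-minuscule $\mu$.

\subsection{The determinant line bundle}
Recall that $\Gr$ is the generic fibre of a Beilinson--Drinfeld Grassmannian $\Gr_{\O_C}$ over $\Spd\O_C$, whose special fibre is the $v$-sheaf attached to the Witt vector affine Grassmannian \cite[\S20.3]{SW20}. Let $\cL^W$ be the line bundle of degree one on the latter (see \S\ref{s:Gr}). For $G=\PGL_n$, it is the determinant bundle of \cite{BS17}.

\begin{Theorem}\label{t:Pic}
There is a line bundle $\cL$ on $\Gr_{\O_C}$ with the following properties:
\begin{enumerate}
\item For every dominant $\mu\neq 0$, we have $\Pic(\Gr_{\leq \mu})=\Z\cdot \cL\cong \Z$.
\item The restriction of $\cL$ to the special fibre is the analytification of $\cL^W$.
\item The automorphisms of $\cL$ that cover the action of the simply connected loop group on the neutral component of $\Gr$ form a non-split central extension of $v$-sheaves
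\[1\to \G_m\to \widehat{L\Gsc}\to L\Gsc\to 1.\]
\end{enumerate}
\end{Theorem}

We also classify the line bundles on all Schubert varieties in the affine flag variety (Proposition~\ref{p:flag}). The induction along Demazure resolutions that we use for this is the one familiar from \cite{Fal03} and \cite{HZ20}. What it requires is a criterion for descending a line bundle along a map that contracts curves. For perfect schemes this is provided by \cite[\S6]{BS17}. We prove such a criterion for $v$-sheaves in Proposition~\ref{p:descent}. Its proof uses an observation of Heuer \cite[\S2]{Heu22}: units modulo units close to $1$ commute with limits of spaces, and the remaining error is controlled by the cohomology of the additive structure sheaf.

\subsection{Sections and maps to rigid spaces}
Up to this point the three Grassmannians behave alike. They differ when we pass to sections. Let $\iota$ be the Weyl group equivariant linear map from coweights to weights that sends $\vartheta^\vee$ to $\vartheta$, where $\vartheta$ is the highest root. Write $V(\lambda)$ for the irreducible $C$-representation of $\Gsc$ of highest weight $\lambda$.

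\begin{Theorem}\label{t:BW}
For every dominant $\mu\neq 0$ and every $n\geq 1$, we have
\[H^0(\Gr_{\leq\mu},\cL^n)=H^0(\Gr_{\mu},\cL^n)\cong V(n\,\iota(\mu)).\]
The common zero locus of these sections is $\Gr_{\leq \mu}\setminus \Gr_\mu$. In particular, $H^0(\Gr,\cL^n)=0$.
\end{Theorem}

\begin{Example}
Let $G=\PGL_2$ and $\mu=\vartheta^\vee$. Over $C[[t]]$, the Schubert variety is a quadric cone in $\P^3$, and the generator of its Picard group has four independent sections. Over $B_{\dR}^+$ there are only three, all vanishing at the vertex.
\end{Example}

The failure of projectivity cannot be repaired by changing the target:

\begin{Theorem}\label{t:constant}
Let $Y$ be a separated rigid space over $C$. Every morphism $\Gr_\mu\to Y$ factors through $\beta$. If $\mu$ is not minuscule, every morphism $\Gr_{\leq\mu}\to Y$ is constant.
\end{Theorem}
This complements the known description of maps in the other direction, from smooth rigid spaces over $p$-adic fields to $\Gr_\mu$, in terms of Griffiths transversality \cite[\S7]{Sch13}\cite{HK23}.

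\subsection{Dependence on the untilt}
Any other untilt $C'$ of $C^\flat$ in characteristic zero equips the same diamonds with a second structure sheaf $\O'$.

\begin{Theorem}\label{t:untilt}
If $C$ and $C'$ define different points of the Fargues--Fontaine curve, then every $\O'$-line bundle on $\Gr_{\leq\mu}$ is trivial.
\end{Theorem}
Consequently, on a product of Schubert varieties at two distinct points of the curve, a line bundle for the structure sheaf of one factor is trivial along the other. This rules out the fusion rule $\cL\boxtimes\cL$ that the determinant bundle satisfies in equal characteristic.

\subsection*{Notation}
We work with small $v$-sheaves over $\Spd \O_C$ in the sense of \cite{Sch17}, viewed as sheaves on perfectoid spaces over $\O_C$. The latter define the sheaves $\O$ and $\O^+$. A line bundle is a $v$-locally free $\O$-module of rank one, and cohomology is $v$-cohomology unless we say otherwise. On perfectoid spaces these are the usual line bundles \cite[Theorem~3.5.8]{KL16}. We do not distinguish a rigid space from its diamond. This does not affect functions on a smooth rigid space, or maps out of it \cite[Proposition~10.2.3]{SW20}.

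A geometric point is a map from $\Spa(K,\O_K)$, where $K$ is a complete algebraically closed non-archimedean field of characteristic $0$ or $p$. We fix a generator $\xi$ of the kernel of $\theta\colon W(\O_{C^\flat})\to\O_C$, and a compatible system $\epsilon\in C^\flat$ of primitive $p$-power roots of unity.

\section{Descent of line bundles}
In this section we give a fibrewise criterion for a line bundle to be a pullback.

\subsection{Maps with acyclic fibres}
\begin{Definition}
A qcqs $v$-sheaf $F$ over a geometric point $\Spa(K,\O_K)$ is \emph{$1$-acyclic} if for every pseudo-uniformiser $\varpi\in K$, the map $\O_K/\varpi\to H^0(F,\O^+/\varpi)$ is an almost isomorphism and $H^1(F,\O^+/\varpi)$ is almost zero.
\end{Definition}
By d\'evissage, it is enough to check this for $|\varpi|$ close to $1$. In particular, the notion does not depend on the untilt of $K^\flat$.

\begin{Lemma}\label{l:P1}
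The point, the projective line and the flag variety of $G$ over $K$ are $1$-acyclic. The degree identifies $\Pic(\P^1_K)$ with $\Z$ in characteristic $0$, and with $\Z\tf$ in characteristic $p$.
\end{Lemma}
\begin{proof}
Let $F$ be one of these varieties. In characteristic $0$, the Primitive Comparison Theorem \cite[Theorem~5.1 and its proof]{Sch13} almost identifies $H^i(F,\O^+/\varpi)$ with $H^i(F,\F_p)\otimes \O_K/\varpi$ for $\varpi\mid p$, and $F$ is connected and simply connected. Since $\P^1_K$ has no non-zero $1$-forms, all of its $v$-line bundles are analytic by \cite[Theorem~1.3]{Heu22}, hence algebraic.

In characteristic $p$, the diamond of $F$ is its perfection. An affine cover of the model $F_0$ over $\F_p$ gives an affinoid perfectoid cover of it. This shows that $H^i(F,\O^+/\varpi)$ is almost $H^i(F_0^{\mathrm{perf}},\O)\otimes \O_K/\varpi$, and $F_0$ has no higher $\O$-cohomology. The Picard group of the perfectoid projective line is computed in \cite{DH21}.
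\end{proof}

\begin{Proposition}\label{p:descent}
Let $f\colon Y\to Z$ be a qcqs map of small $v$-sheaves over $\Spd\O_C$ whose geometric fibres are $1$-acyclic. Let $L$ be a line bundle on $Y$.
\begin{enumerate}
\item We have $f_\ast\O=\O$. In particular, $f^\ast$ is fully faithful on line bundles.
\item The points of $Z$ at which $L$ is trivial on the geometric fibre form an open subset.
\item Over this open subset, $f_\ast L$ is a line bundle and $f^\ast f_\ast L=L$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Everything is $v$-local on $Z$, because $v$-covers induce quotient maps of topological spaces. So let $Z=\Spa(A,A^+)$ be strictly totally disconnected, with a pseudo-uniformiser $\pi$. As $Y$ is qcqs, it has a $v$-hypercover by affinoid perfectoid spaces $Y_i=\Spa(R_i,R_i^+)$ with $L$ trivial on $Y_0$. The complex $R_\bullet^+/\pi^2$ almost computes the cohomology of $\O^+/\pi^2$ on $Y$ \cite[Proposition~8.8]{Sch17}. We denote base change to a subspace of $Z$ by an index.

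Let $z=\Spa(K,K^+)$ be a connected component of $Z$. It is the limit of its open and closed neighbourhoods $U$, so for all $j\geq 1$ we have
\begin{equation}\label{eq:limit}
R_{i,z}^+/\pi^j=\textstyle\varinjlim_U R_{i,U}^+/\pi^j.
\end{equation}
Replacing $K^+$ by $\O_K$ leaves $R_{i,z}$ unchanged and changes $R_{i,z}^+$ by an almost isomorphism. Therefore the assumption shows that
\begin{itemize}
\item[$(\ast)$] $H^1(R^+_\bullet/\pi^2)$ and the kernel and cokernel of $A^+/\pi^2\to H^0(R_\bullet^+/\pi^2)$ are killed by $\pi$.
\end{itemize}
Indeed, these groups are the global sections of sheaves on the profinite set $\pi_0(Z)$, and by \eqref{eq:limit} their stalks are almost zero. The same holds over any open and closed $U\subseteq Z$.

For part 1, let $g\in \O^+(Y)$. By $(\ast)$ we can write $\pi g=a+\pi^2g'$ with $a\in A^+$ and $g'\in \O^+(Y)$. Thus $g=a/\pi+\pi g'$, and iterating this shows that $g$ comes from $A$. For injectivity, a non-zero element of the kernel of $A\to \O(Y)$ could be scaled into $A^+\setminus\pi A^+$, contrary to $(\ast)$.

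It follows that $L$ is a pullback as soon as it is one $v$-locally on the base. In particular, triviality on a geometric fibre depends only on the underlying point of $Z$. For parts 2 and 3, it remains to show that if $L$ is trivial over $z$, then it is trivial over some $U$.

The line bundle $L$ is given by a cocycle $c\in R_1^\times$, and by assumption $c=\partial b$ over $z$ for some $b\in R_{0,z}^\times$. Use \eqref{eq:limit} to approximate $b$ and $b^{-1}$ by elements $b',b''\in R_{0,U}$. If the approximations are close enough, then $b'b''\in 1+\pi R_0^+$ and $c/\partial b'\in 1+\pi^3R_1^+$ hold over $z$. By \eqref{eq:limit}, the first relation holds after shrinking $U$, so that $b'$ is a unit, and then the second holds after shrinking $U$ again. Replacing $Z$ by $U$, we may therefore assume that
\[c=1+\pi^ja\quad\text{with }a\in R_1^+\text{ and }j\geq 3.\]
Then $a$ is an additive cocycle modulo $\pi^2$. By $(\ast)$, there is $e\in R_0^+$ whose additive coboundary is $\pi a$ modulo $\pi^2$. As $2j-2\geq j+1$, we obtain
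\[c/\partial(1+\pi^{j-1}e)\in 1+\pi^{j+1}R_1^+.\]
Repeating this, the product of the corrections converges in $1+\pi R_0^+$ and trivialises $c$.
\end{proof}

\subsection{Bundles of projective lines}
By a pointed $\P^1$-bundle we mean a map $q\colon Y\to Z$ obtained by twisting $\P^1$ with a torsor under the stabiliser of a point in $\PGL_2$. It comes with a section $\Delta\colon Z\to Y$ and with a line bundle $\O(\Delta)$ that has a canonical section vanishing exactly on $\Delta$. Put $N:=\Delta^\ast\O(\Delta)$.

\begin{Corollary}\label{c:bundle}
The degree of a line bundle $L$ on the geometric fibres of $q$ is locally constant on $Z$. If it is everywhere equal to $d\in \Z$, then
\[L\cong q^\ast(\Delta^\ast L\otimes N^{-d})\otimes\O(d\Delta).\]
\end{Corollary}
\begin{proof}
To prove the first part near a given point, we may replace $L$ by a power, so that its degree $d$ at this point is an integer. Both parts now follow from Lemma~\ref{l:P1} and Proposition~\ref{p:descent} applied to $L\otimes \O(-d\Delta)$.
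\end{proof}

\section{The Picard group}
We now prove Theorem~\ref{t:Pic}, by first treating the affine flag variety.

\subsection{Schubert varieties}
We recall what we need from \cite[\S\S VI.1, VI.2, VI.5]{FS21}. For a perfectoid pair $(R,R^+)$ over $\O_C$, let $B^+(R)$ be the $\xi$-adic completion of $W(R^{\flat+})[1/[\varpi]]$, where $\varpi\in R^\flat$ is a pseudo-uniformiser. Over $C$ this is $B_{\dR}^+(R)$, and in characteristic $p$ it is $W(R)$. Set
\[L^+G(R):=G(B^+(R)),\qquad LG(R):=G(B^+(R)[\tfrac1\xi]).\]
Fix a split maximal torus $T$ and a Borel subgroup containing it, and let $I\subseteq L^+G$ be the preimage of the Borel subgroup under $\theta$. Then $\Gr_{\O_C}=LG/L^+G$, and we put $\Fl:=LG/I$.

Let $W$ be the Weyl group, with longest element $w_0$, and let $\wt W=X_\ast(T)\rtimes W$. We represent $\nu\in X_\ast(T)$ by $\xi^\nu\in LG$. Let $\bS$ be the set of simple affine reflections, with affine roots $\alpha_s$. The one outside $W$ is $s_0=\xi^{-\vartheta^\vee}s_\vartheta$. Each $s\in\bS$ defines a parahoric subgroup $P_s\supseteq I$, which acts on $P_s/I\cong\P^1$ through $\PGL_2$.

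For $w\in \wt W$, choose a reduced expression $w=\tau s_1\cdots s_l$ with $\tau$ of length zero and $s_1,\dots,s_l\in\bS$. The Schubert variety
\[S_w:=\tau P_{s_1}\cdots P_{s_l}/I\subseteq \Fl\]
is a closed subsheaf, proper over $\Spd\O_C$, and is the image of an iterated $\P^1$-bundle. Its geometric points are those of the cells $IvI/I$ with $v\leq w$. In each geometric fibre, $S_w$ is connected and the cell of $w$ is dense. We use $\tau$ as a base point.

An \emph{$s$-line} is a geometric fibre of $\Fl\to LG/P_s$. By the Bruhat decomposition, for each $s$-line there is $v<vs$ such that the line has one point in the cell of $v$ and all its other points in the cell of $vs$.

\begin{Lemma}\label{l:step}
Let $w=w's>w'$ and $\wt S:=S_{w'}\times_{LG/P_s}\Fl$, with projections
\[S_{w'}\xleftarrow{\ q\ }\wt S\xrightarrow{\ m\ }S_w.\]
Then $q$ is a $\P^1$-bundle, pointed by the diagonal $\Delta$. The map $m$ is qcqs, and each of its geometric fibres is a point or an $s$-line contained in $S_{w'}$.
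\end{Lemma}
\begin{proof}
The map $q$ is the twist of $P_s/I$ by the $I$-torsor $LG\to \Fl$. The map $m$ is surjective by definition of $S_w$, and qcqs because both sides are proper. Its fibre over $x$ is the intersection of $S_{w'}$ with the $s$-line through $x$. With $v$ as above, this is the whole line if $vs\leq w'$, and the point in the cell of $v$ otherwise.
\end{proof}

\begin{Lemma}\label{l:degree}
Let $L$ be a line bundle on a geometric fibre of $S_w$. If this fibre contains an $s$-line, then it contains $\tau P_s/I$, and $L$ has the same degree on both.
\end{Lemma}
\begin{proof}
Let $v<vs$ be attached to the given line, so that $vs\leq w$. Both lines are fibres of the $\P^1$-bundle $S_v\times_{LG/P_s}\Fl\to S_v$, whose total space maps to $S_{vs}\subseteq S_w$. As $S_v$ is geometrically connected, Corollary~\ref{c:bundle} applies.
\end{proof}

\subsection{The affine flag variety}
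Let $\lambda=(\lambda_s)\in\Z^{\bS}$. We say that a line bundle has \emph{type $\lambda$} if, for all $s$, it has degree $\lambda_s$ on every $s$-line on which it is defined. A \emph{rigidification} is a trivialisation at the base point.

\begin{Proposition}\label{p:flag}
Let $Z$ be a small $v$-sheaf over $\Spd\O_C$. For all $w$ and $\lambda$, there is a rigidified line bundle $\cL(\lambda)$ of type $\lambda$ on $S_{w,Z}$, unique up to unique isomorphism. In particular,
\[\Pic(S_{w,C})=\Z^{\{s\in \bS\,\mid\, \tau s\leq w\}}.\]
\end{Proposition}
\begin{proof}
We argue by induction on the length of $w$, the case $w=\tau$ being trivial. Let $w=w's>w'$. By Lemmas~\ref{l:P1} and~\ref{l:step}, Proposition~\ref{p:descent} applies to $q$ and $m$. Thus $\O(S_{w,Z})=\O(S_{w',Z})=\O(Z)$, so rigidified line bundles have no automorphisms.

Let $L'$ be the rigidified bundle of type $\lambda$ on $S_{w',Z}$, and put
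\begin{equation}\label{eq:step}
\wt L:=q^\ast(L'\otimes N^{-\lambda_s})\otimes\O(\lambda_s\Delta).
\end{equation}
If $L$ is rigidified of type $\lambda$ on $S_{w,Z}$, then $m^\ast L$ has degree $\lambda_s$ on the fibres of $q$ and restricts to $L'$ along $\Delta$. Hence $m^\ast L\cong\wt L$ by Corollary~\ref{c:bundle}. Since $m^\ast$ is fully faithful, this proves uniqueness.

For existence, let $\ell$ be an $s$-line in $S_{w'}$. Its preimage under $q$ is $\ell\times\ell$. On this surface, $\wt L$ has bidegree
\[(\lambda_s-2\lambda_s,0)+(\lambda_s,\lambda_s)=(0,\lambda_s).\]
So $\wt L$ is trivial on all geometric fibres of $m$, and descends to a line bundle $L$ on $S_{w,Z}$ which extends $L'$. By Lemma~\ref{l:degree}, we can check that $L$ has type $\lambda$ on the lines $\tau P_t/I\subseteq S_w$. For $t\neq s$, such a line lies in $S_{w'}$. For $t=s$ it is a fibre of $q$, on which the degree is $\lambda_s$.

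Finally, every line bundle on $S_{w,C}$ has a type, by Lemmas~\ref{l:P1} and~\ref{l:degree}.
\end{proof}
By uniqueness, the $\cL(\lambda)$ for varying $w$ glue to a line bundle on $\Fl$.

\subsection{The affine Grassmannian}\label{s:Gr}
The geometric fibres of $\Fl\to\Gr_{\O_C}$ are translates of the finite flag variety $S_{w_0}$. By Propositions~\ref{p:descent} and~\ref{p:flag}, the bundle $\cL(\lambda)$ therefore descends if and only if $\lambda_s=0$ for all $s\neq s_0$.

\begin{Definition}
Let $\Lambda_0\in\Z^{\bS}$ be the basis vector at $s_0$. The \emph{determinant line bundle} $\cL$ is the descent of $\cL(\Lambda_0)$ to $\Gr_{\O_C}$.
\end{Definition}
Likewise, $\cL^W$ is the line bundle whose pullback to the Witt vector affine flag variety has type $\Lambda_0$. It exists by \cite[Theorem~3.1]{HZ20} and \cite[\S6]{BS17}.

From now on, $\Gr$ and its Schubert varieties are taken over $C$. The group $T(\Q_p)$ fixes the base points, so by uniqueness its action lifts to $\cL$. On each connected component, two lifts differ by a character.

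\begin{Lemma}\label{l:weights}
If $\xi^\nu$ and $\xi^{\nu'}$ lie in the same component of $\Gr$, the characters of $T(\Q_p)$ on the fibres of $\cL$ at these points differ by $\iota(\nu-\nu')$.
\end{Lemma}
\begin{proof}
We work on $\Fl$, where it suffices to compare the points $v=\xi^\nu u$ and $vs=\xi^{\nu'}u'$ for $s\in\bS$, with $u,u'\in W$. They are the two fixed points on an $s$-line. For a line bundle of degree $d$ on this line, the characters at $v$ and $vs$ differ by $d$ times the tangent character at $v$. If $s\neq s_0$, then $d=0$ and $\nu=\nu'$. If $s=s_0$, then $d=1$, the tangent character is $u\vartheta$, and $\nu-\nu'=u\vartheta^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Pic}]
The preimage of $\Gr_{\leq\mu}$ in $\Fl$ is $S_{w_\mu,C}$, where $w_\mu$ is the longest element of $W\xi^\mu W$. As $\mu\neq 0$, every simple affine reflection occurs in $w_\mu$, so this Schubert variety has Picard group $\Z^{\bS}$. Pullback identifies $\Pic(\Gr_{\leq\mu})$ with the subgroup of bundles that are trivial on the fibres, which is $\Z\Lambda_0$. This is part 1.

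Part 2 follows from the uniqueness in Proposition~\ref{p:flag} for $Z=\Spd k$, because pullback to $\Fl$ is fully faithful.

For part 3, let $g\in L\Gsc(Z)$. Left translation by $g$ preserves $s$-lines, so $g^\ast\cL$ and $\cL$ have the same type, and they differ by a line bundle on $Z$. Hence $g$ lifts to $\cL$ locally on $Z$, uniquely up to $\O^\times(Z)$. This gives the central extension. A splitting would define an action of $L\Gsc(C)$ on $\cL$. The stabiliser of each point $\xi^\nu$ in the neutral component is conjugate to $\Gsc(B_{\dR}^+(C))$. This group is perfect, so it would act trivially on the fibre. That contradicts Lemma~\ref{l:weights}.
\end{proof}

\section{Sections of the determinant line bundle}
In this section we work over $C$ and prove Theorems~\ref{t:BW} and~\ref{t:constant}. The reason for the difference from equal characteristic is that $B_{\dR}^+/\xi^2$ carries no more functions than its quotient $\A^1$.

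\subsection{Functions on truncated period sheaves}
Let $\B_r$ be the $v$-sheaf $R\mapsto B_{\dR}^+(R)/\xi^r$. The following argument is a variant of the computation on the perfectoid torus which shows that Faltings' extension does not split, see \cite[\S6]{Sch13}.

\begin{Lemma}\label{l:B2}
Let $V\subseteq\A^d$ be open, and let $\theta^{-1}(V)$ be its preimage in $\B_r^d$. Any morphism $f$ from $\theta^{-1}(V)$ to a separated rigid space $Y$ factors through $V$.
\end{Lemma}
\begin{proof}
By induction on $r$ and $v$-descent, it suffices to show that for $r\geq 2$, the map $f$ is invariant under translation by $\xi^{r-1}\B_r$ in each coordinate. As $Y$ is separated, we can test this at a geometric point $x$. After enlarging $C$, we may assume that $x$ is a $C$-point. Let $e$ be a standard basis vector and put
\[g(b):=f(x+\xi^{r-2}be),\qquad b\in \B_2.\]
This is defined on an open neighbourhood of the line $\xi\B_2\cong\A^1$. We have to show that $g$ is constant on this line. By the identity theorem, it is enough to do so on a disc around $0$.

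Let $Y_0\subseteq Y$ be an affinoid open containing $g(0)$. Let $D$ be the product of the perfectoid torus $\Spa C\langle X^{\pm1/p^\infty}\rangle$ and the closed unit disc with coordinate $y$. Consider
\[\phi\colon D\to\B_2,\qquad \phi(X^\flat,y):=[X^\flat](1+\xi y)-1.\]
The map $\Z_p\times D\to \B_2$, $(a,z)\mapsto a\phi(z)$ is zero on $\{0\}\times D$. Since $D$ is quasi-compact, $p^j\phi$ has image in $g^{-1}(Y_0)$ for some $j$. For $h\in\O(Y_0)$, we can thus expand
\[h\circ g\circ p^j\phi=\textstyle\sum_{i\in\Z[1/p]}X^iF_i(y).\]
Here the coefficients are $v$-functions on the disc, by uniqueness of such expansions over any affinoid perfectoid base. So $F_i\in C\langle y\rangle$.

We have $[\epsilon]\equiv 1+\xi c$ modulo $\xi^2$ with $0\neq c\in\O_C$, since $[\epsilon]-1$ is a uniformiser of $B_{\dR}^+(C)$. Therefore $\phi(\epsilon X^\flat,y)=\phi(X^\flat,y+c)$. Comparing coefficients gives
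\[F_i(y+c)=(\epsilon^i)^\sharp F_i(y).\]
As $(\epsilon^i)^\sharp$ is a root of unity, $F_i$ has a non-zero period. It thus takes the value $F_i(0)$ infinitely often, and is constant. Setting $X^\flat=1$, we see that $h(g(p^j\xi y))$ does not depend on $y$. Since $h$ was arbitrary, $g$ is constant on a disc.
\end{proof}

Let $P_\mu\subseteq G$ be the parabolic subgroup with roots $\langle\alpha,\mu\rangle\leq 0$. Then $\beta$ is given by $g\xi^\mu\mapsto \theta(g)P_\mu$ for $g\in L^+G$. Let $U$ be the unipotent radical of the opposite parabolic, which we identify with the big cell of $G/P_\mu$. The $I$-orbits in $\Gr_\mu$ are the preimages of the Bruhat cells, and the open one is $\beta^{-1}(U)$.

\begin{Corollary}\label{c:BB}
For any open $V\subseteq G/P_\mu$, every morphism from $\beta^{-1}(V)$ to a separated rigid space factors uniquely through $V$. In particular, $\O(\beta^{-1}(V))=\O(V)$.
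\end{Corollary}
\begin{proof}
Uniqueness holds because $\beta$ is a $v$-cover. The translates of $U$ under the Zariski-dense group $G(\Q_p)\subseteq L^+G(C)$ cover $G/P_\mu$, so we may assume $V\subseteq U$. The preimage of $UP_\mu$ in $L^+G$ is $L^+U\cdot L^+P_\mu$, and $L^+P_\mu$ fixes $\xi^\mu$. Thus $u\mapsto u\xi^\mu$ defines a $v$-cover $U(\B_r)\to\beta^{-1}(U)$ over $U$ for $r\gg 0$. As $U$ is an affine space, Lemma~\ref{l:B2} applies.
\end{proof}

\subsection{The extremal section}
Next we construct one section, as in the classical proof of Chevalley's formula.

\begin{Lemma}\label{l:section}
There is $\sigma\in H^0(\Gr_{\leq\mu},\cL)$ whose non-vanishing locus is $\beta^{-1}(U)$.
\end{Lemma}
\begin{proof}
We regard $\Z^{\bS}$ as the dual of the affine coroot lattice. The affine Weyl group then acts by $s\lambda=\lambda-\lambda_s\alpha_s$, where $\alpha_s$ stands for the vector $(\langle\alpha_s,\alpha_t^\vee\rangle)_{t\in\bS}$.

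In the situation of Lemma~\ref{l:step}, the bundle $N$ is the homogeneous line bundle attached to the action of $I$ on the tangent line of $P_s/I$ at the base point. Its degree on $t$-lines is $\langle\alpha_s,\alpha_t^\vee\rangle$. So \eqref{eq:step} becomes
\[m^\ast\cL(\lambda)\cong q^\ast\cL(s\lambda)\otimes\O(\lambda_s\Delta).\]
If $\lambda_s\geq0$, we can multiply a section of $\cL(s\lambda)$ on $S_{w'}$ by the canonical section of $\O(\lambda_s\Delta)$. Since $m_\ast\O=\O$, the product is a section of $\cL(\lambda)$ on $S_w$.

Now let $w=\tau s_1\cdots s_l$ be reduced, and put
\[\gamma_i:=s_l\cdots s_{i+1}\alpha_{s_i}^\vee,\qquad n_i:=\langle\Lambda_0,\gamma_i\rangle.\]
The $\gamma_i$ are distinct positive affine coroots, so $n_i\geq 0$. Iterating the construction, we get a section of $\cL(\Lambda_0)$ on $S_w$ with non-vanishing locus $\tau A_1\cdots A_l/I$. Here $A_i=Is_iI$ if $n_i>0$, and $A_i=P_{s_i}$ if $n_i=0$.

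We apply this to a reduced expression for $w_\mu=w'w_0$ that ends in one for $w_0$. The $\gamma_i$ belonging to $w_0$ are exactly the positive coroots of $G$, and these are exactly the positive affine coroots killed by $\Lambda_0$. Hence the non-vanishing locus is $Iw'L^+G/I$, the preimage of the open $I$-orbit in $\Gr_\mu$. The section descends to $\Gr_{\leq\mu}$ by Proposition~\ref{p:descent}.1.
\end{proof}

\subsection{The Borel--Weil theorem}
\begin{proof}[Proof of Theorem~\ref{t:BW}]
For $g\in G(\Q_p)$ we have $g^\ast\cL\cong\cL$, so the translate $g\sigma$ is a section of $\cL$, well-defined up to a scalar. It trivialises $\cL$ on $\beta^{-1}(gU)$. By Corollary~\ref{c:BB}, the transition functions between these trivialisations come from $G/P_\mu$. They define an analytic, hence algebraic, line bundle $\cM$ with
\[\cL|_{\Gr_\mu}=\beta^\ast\cM\qquad\text{and}\qquad H^0(\Gr_\mu,\cL^n)=H^0(G/P_\mu,\cM^n).\]
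By the same corollary, the action of $T(\Q_p)$ on $\cL$ descends to $\cM$.

Let $\lambda$ be the weight of $\cM$ at the base point, for its $\Gsc$-linearisation. For $u\in W$, the weights at the base point and at $uP_\mu$ differ by $\lambda-u\lambda$. By Lemma~\ref{l:weights}, they also differ by $\iota(\mu)-u\iota(\mu)$. So $\lambda-\iota(\mu)$ is $W$-invariant, and thus zero. The classical Borel--Weil theorem now gives
\[H^0(G/P_\mu,\cM^n)\cong V(n\,\iota(\mu)).\]

As $\Gr_\mu$ is dense in $\Gr_{\leq\mu}$, and a section that vanishes at every point is zero, $H^0(\Gr_{\leq\mu},\cL^n)$ is a subspace of this representation. It contains the $(g\sigma)^n$ for $g\in G(\Q_p)$. These span, because the representation is irreducible and $G(\Q_p)$ is Zariski-dense. This proves the formula, and Lemma~\ref{l:section} gives the common zero locus. Finally, every $\Gr_{\leq\mu}$ lies in the boundary of a larger Schubert variety, so $H^0(\Gr,\cL^n)=0$.
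\end{proof}

\subsection{Maps to rigid spaces}
\begin{proof}[Proof of Theorem~\ref{t:constant}]
The first part is contained in Corollary~\ref{c:BB}. Let $\mu\neq 0$ be non-minuscule, and let $f\colon\Gr_{\leq\mu}\to Y$ be a morphism.

Consider the fibre of $\beta$ over the point fixed by the Borel subgroup. It is an $I$-orbit, and it is not a point since $\langle\alpha,\mu\rangle\geq2$ for some root $\alpha$. Its closure $E$ is therefore the image of some $S_w$, where $w\neq \tau$ is minimal in $wW$. A reduced expression of $w$ ends in $s_0$. Hence $E$ contains the point $\tau$ and the image $\ell$ of the line $\tau P_{s_0}/I$.

By the first part, $f$ maps each fibre of $\beta$ over a $C$-point to a closed point of $Y$. So $f$ is constant on $gE$ for all $g\in L^+G(C)$.

The point $\tau$ lies in the closed $L^+G$-orbit $\Gr_{\mu_0}$ of its component, where $\mu_0$ is zero or minuscule. We claim that $f$ is constant on $\Gr_{\mu_0}(C)$. For $\mu_0=0$ there is nothing to show. Otherwise, $\Gr_{\mu_0}=G/P_{\mu_0}$ for a maximal parabolic $P_{\mu_0}$. Its Schubert line is $\ell$, as the component has only one $I$-orbit of dimension one. Any two points of $G/P_{\mu_0}$ are joined by a chain of translates of $\ell$, which proves the claim.

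Every $C$-point of $\Gr_\mu$ lies in some $gE$, and each $gE$ meets $\Gr_{\mu_0}$. So $f$ takes the value $f(\tau)$ on $\Gr_\mu(C)$. The same argument applies after any extension of $C$. Thus the closed subset $f^{-1}(f(\tau))$ contains the dense subset $\Gr_\mu$, and $f$ is constant.
\end{proof}

\section{Changing the untilt}
It remains to prove Theorem~\ref{t:untilt}. Let $\sharp'\colon\O^\flat\to\O'$ be the sharp map of the second untilt. The function $\log[\epsilon]$ vanishes only at the point of the Fargues--Fontaine curve defined by $C$. The assumption of the theorem therefore says that
\[\log(\epsilon^{\sharp'})\neq0.\]
This condition persists when we enlarge $C^\flat$.

\begin{Lemma}\label{l:P1-untilt}
Under this assumption, every $\O'$-line bundle on $\P^1_C$ is trivial.
\end{Lemma}
\begin{proof}
We use the sheaf $\bOx=\O^\times/(1+\O^{\circ\circ})$ of \cite[\S2]{Heu22}. Two facts about it are proved there. It sits in an exponential sequence $0\to\O\to\O^\times\tf\to\bOx\to1$, in both the \'etale and the $v$-topology. Moreover, its $H^1$ on a smooth rigid space is the same in both topologies. As $\O$ has no higher \'etale cohomology on $\P^1_C$, it follows that
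\[H^1(\P^1_C,\bOx)=\Z\tf\cdot[\O(1)].\]

The sharp maps identify $\bOx$ with $\O^{\flat\times}/(1+\O^{\flat\circ\circ})$, and with the analogous quotient of $\O'^\times$. We obtain morphisms of short exact sequences
\[\begin{array}{ccccccccc}
0&\to&\Q_p(1)&\to&\O^{\flat\times}&\xrightarrow{\ \sharp\ }&\O^\times\tf&\to&1\\[2pt]
&&\downarrow&&\phantom{\scriptstyle\sharp'}\downarrow{\scriptstyle\sharp'}&&\downarrow\\[2pt]
0&\to&\O'&\xrightarrow{\exp}&\O'^\times\tf&\to&\bOx&\to&1,
\end{array}\]
where the left vertical map sends $\epsilon$ to $\log(\epsilon^{\sharp'})$. So the boundary of $[\O(1)]$ in $H^2(\P^1_C,\O')$ is the image of the first Chern class of $\O(1)$ under this map.

Since $\O^+$ and $\O'^+$ agree modulo a suitable pseudo-uniformiser, the Primitive Comparison Theorem and completeness give
\[H^i(\P^1_C,\O')=H^i(\P^1_C,\Q_p)\otimes_{\Q_p} C'.\]
Hence the boundary of $[\O(1)]$ is non-zero, and $H^1(\P^1_C,\O')=0$. The bottom row now shows that the group of $\O'$-line bundles is $p$-power torsion. But its $p$-torsion is a quotient of $H^1(\P^1_C,\F_p)=0$ by the Kummer sequence.
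\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:untilt}]
We regard all diamonds as $v$-sheaves over $\Spd C'$. This does not affect $1$-acyclicity, so Proposition~\ref{p:descent} applies to $\O'$-line bundles and the maps $q$ and $m$ of Lemma~\ref{l:step}. Let $L$ be an $\O'$-line bundle on $S_{w,C}$. By Lemma~\ref{l:P1-untilt}, $m^\ast L$ is trivial on the geometric fibres of $q$, so it comes from $S_{w',C}$. By induction on the length it is trivial, and then so is $L$, since $m^\ast$ is fully faithful. The theorem follows because pullback along $S_{w_\mu,C}\to\Gr_{\leq\mu}$ is fully faithful as well.
\end{proof}

\end{document}
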